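# The p-adic Beilinson conjecture for zeta functions of totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $p$-adic analogue of Borel's theorem for every totally real field $F$, every prime $p$ and every odd $n\ge3$. The value at $n$ of the $p$-adic zeta function is the syntomic regulator of $K_{2n-1}(F)$, times the Euler factor at $p$, times the same algebraic number that occurs in Borel's formula for $\zeta_F(n)$. We deduce the $p$-part of Lichtenbaum's conjecture for $F$, at each odd unramified $p$, for all but finitely many $n$. The proof is a $p$-adic version of Siegel's mean value formula.

## 1. Introduction

Solomon [So] showed that a strengthened $p$-adic Stark conjecture at $s=1$ would express the values of $p$-adic zeta functions of totally real fields at all integers as determinants of higher $p$-adic regulators of global elements. He suggested comparing this with the predictions of Perrin-Riou [PR]. We prove the predicted regulator formula unconditionally for Dedekind zeta functions.

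Let $F$ be totally real of degree $d$, with ring of integers $\mathcal O$ and discriminant $d_F$. Let $n\ge3$ be odd and let $p$ be any prime. Fix a finite extension $k/\mathbb Q_p$ containing all conjugates of $F$, and an abstract field embedding $k\subset\mathbb C$. This identifies the embeddings $\sigma_1,\dots,\sigma_d$ of $F$ into $k$ with its real embeddings.

The group $K_{2n-1}(\mathcal O)$ has rank $d$ [Bo2]. For a basis $y_1,\dots,y_d$ modulo torsion, put
$$R_\infty=\det\big(\mathrm{reg}_\infty(\sigma_iy_j)\big)\in\mathbb R^\times,\qquad R_p=\det\big(\mathrm{reg}_p(\sigma_iy_j)\big)\in k .$$
Here $\mathrm{reg}_\infty$ and $\mathrm{reg}_p$ are the Beilinson and syntomic Chern characters, normalized as in [BBJR]. Borel's theorem [Bo3] says that
$$\zeta_F(n)=Q\cdot R_\infty/\sqrt{d_F}\qquad\text{with }Q\in\mathbb Q^\times .$$
Let $\zeta_F^{(p)}$ be $\zeta_F$ without its Euler factors above $p$. The $p$-adic zeta value [DR, CN] is
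$$\zeta_{F,p}(n)=L_p(n,\omega^{1-n},F)=\lim_{i\to\infty}\zeta_F^{(p)}\big(n-2(p-1)p^i\big).\tag{1}$$

**Theorem A.** *For every totally real $F$, every prime $p$ and every odd $n\ge3$,*
$$\zeta_{F,p}(n)=Q\cdot\prod_{\mathfrak p\mid p}(1-\mathrm N\mathfrak p^{-n})\cdot R_p/\sqrt{d_F},$$
*with the same rational number $Q$. Equivalently, $\zeta_{F,p}(n)=(R_p/R_\infty)\,\zeta_F^{(p)}(n)$.*

This proves parts (1) and (2) of the conjecture of Besser, Buckingham, de Jeu and Roblot for totally real fields [BBJR, §2], which is a case of Perrin-Riou's conjecture.

**Theorem B.** *Let $p$ be odd and unramified in $F$, and suppose $\zeta_{F,p}(n)\ne0$. Then the $p$-part of Lichtenbaum's conjecture holds: the rational numbers*
$$\frac{\zeta_F^*(1-n)}{(2\pi)^{d(1-n)}R_\infty}\qquad\text{and}\qquad\frac{\#K_{2n-2}(\mathcal O)}{\#K_{2n-1}(\mathcal O)_{\rm tors}}$$
*have the same $p$-adic valuation, where $\zeta_F^*$ denotes the leading coefficient. For given $F$ and $p$, the non-vanishing hypothesis holds for all but finitely many odd $n$.*

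**Previous results.**

- For $F$ abelian over $\mathbb Q$, Theorem A follows from the work of Coleman [Cm], Gros [Gr] and Besser–de Jeu; see [BBJR, §4]. That proof uses cyclotomic elements. For non-abelian $F$ the evidence was numerical [BBJR].
- The analogue at $n=1$ is Colmez's residue formula [Cz].
- The Iwasawa main conjecture relates $\zeta_{F,p}(n)$ to $R_p$ up to a $p$-adic unit [KN], but gives no link with $\zeta_F(n)$.
- Away from $2$, Lichtenbaum's conjecture is known for abelian fields [HK1, BG]. It is also known for totally real fields and even $n$, where there is no regulator [Wi]. See [GGY] for recent computations beyond these cases.

To my knowledge, neither theorem was known for any non-abelian totally real field. We do not prove that $R_p\neq0$, which is part (3) of the conjecture in [BBJR] and an analogue of Leopoldt's conjecture. Nor do we prove the refinement to individual Artin characters.

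**Method.** The product of the archimedean regulator classes of weights $3,5,\dots,n$ is the volume form of the symmetric space of $SL_n/F$. We replace the classes of weight $n$ by their $p$-adic counterparts and keep the others archimedean. This is why Theorem A needs no non-vanishing hypothesis.

An Eisenstein construction trivializes the product of the $p$-adic classes on arithmetic groups (§4). Stokes' theorem then moves the integral to the Borel–Serre boundary. A dimension count shows that only the faces attached to lines contribute (§6), and each of these gives a $p$-adic partial zeta value (§5). We compare the result with Siegel's formula and fix one universal constant using abelian fields (§7).

Section 4 adapts the topological polylogarithm of Nori and Beilinson–Kings–Levin [No, BKL], and the theta series of Thom forms in [BCG]. The cocycle in §3 is built from Sczech's [Sc]. The trivialization is a $p$-adic relative of a vanishing theorem of Bismut and Lott [BL].

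## 2. Notation

The abelian case being known, we assume $d\ge3$ in §§2–7.

**Signs and constants.** Products over $\sigma$ are ordered, and product spaces are oriented, by the order $\sigma_1,\dots,\sigma_d$. Every sign written $\pm$ comes from the Koszul rule: we either interchange two objects whose degrees are affine functions of $d$, or reorder a $d$-fold product. Such a sign has the form $(-1)^{a_0+a_1d+a_2\binom d2}$, with the $a_i$ depending only on $n$. Thus *it depends only on $n$ and on $d$ modulo $4$*. We write $A\doteq B$ if $A=\pm\kappa^dB$ with $\kappa\in\mathbb R^\times$ depending only on $n$.

**Groups.** Put $q=p^2$ and $m=d(2n-1)$. By Chebotarev's theorem, choose a totally positive $\varpi\equiv1\pmod q$ generating a prime ideal of $\mathcal O$. Put $R=\mathcal O[1/\varpi]$ and
$$G=\{g\in GL_n(R):g\equiv1\ (q),\ \det g\in\varpi^{\mathbb Z}\},\qquad G^1=G\cap SL_n(R),\qquad\Gamma=G\cap SL_n(\mathcal O).$$
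These groups are torsion-free, and we regard them as discrete. Let $G'=G\times\langle a\rangle$, where $a$ acts as the scalar $1+q$.

Let $V=F^n$, $\Lambda=e_1+qR^n$ and $\Lambda_0=e_1+q\mathcal O^n$. Note that $0\notin\Lambda$. A *subspace* is an $F$-subspace $W\subset V$. We write $P_W$ and $\Gamma_W$ for its stabilizers in $G$ and $\Gamma$, and put $W_{\mathbb R}=W\otimes_{\mathbb Q}\mathbb R$ and $W_k=W\otimes_{\mathbb Q}k$.

A *diagram* is a $G$-equivariant covariant functor $W\mapsto M_W$ from subspaces to complexes. A *derived morphism* is a zigzag of equivariant morphisms whose backward arrows are quasi-isomorphisms.

**Forms.** Let $B_0\subset V_k=(k^n)^d$ be the rigid open unit polydisc, with standard volume form $\mathrm dz$. Put $B=e_1+B_0$. Then $G'$ preserves $B$, and $\Lambda\subset B$. The de Rham complex $\Omega$ of $B$ is a resolution of $k$.

Let $\nu_W$ be a nonzero constant top form on $V_k/W_k$, and put
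$$\mathcal F_W=\nu_W\wedge\Omega\subset\Omega .$$
This is a diagram, with $\mathcal F_0=\Omega^{nd}[-nd]$ and $\mathcal F_V=\Omega$. Choose a basis of $\mathcal O_k^{nd}$ adapted to $W_k$ and integrate power series along $W_k$. This shows that the only cohomology of $\mathcal F_W$ is the space of top forms on the image polydisc $B/W\subset V_k/W_k$.

## 3. Regulator classes

Let $X_n=SL_n(\mathbb R)/SO_n$, viewed as positive definite matrices $h$ modulo scalars. For odd $j\ge3$, let $b_j$ be the continuous cohomology class of $GL_n(\mathbb R)$ given by the invariant form $\mathrm{tr}\big((h^{-1}\mathrm dh)^{2j-1}\big)$. We use three standard facts. The first two come from the cohomology of the compact duals $SU_r/SO_r$ [Bo1, §31; Bo2].

* **(V1)** The product $b_3b_5\cdots b_n$ is a nonzero multiple of the volume class of $X_n$.
* **(V2)** Let $e$ be the Euler class of the standard representation of $GL_{n-1}(\mathbb R)$. Then $e\,b_3\cdots b_{n-2}$ is a nonzero multiple of the volume class of $X_{n-1}$. Both have coefficients twisted by $\mathrm{sgn}\det$.
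* **(V3)** On the stabilizer of a line, $b_j$ is pulled back from the quotient $GL_{n-1}(\mathbb R)$. Indeed, continuous classes of a parabolic are inflated from its Levi quotient, and $b_j$ is additive and vanishes on $GL_1$.

A nonzero multiple $c_\infty$ of the stable class $b_n$ represents $\mathrm{reg}_\infty$ [Bu].

Huber and Kings [HK2] prove that $\mathrm{reg}_p$ is represented by a compatible system of locally analytic classes $c_p\in H^{2n-1}(GL_r(\mathcal O_k),k)$. Under Lazard's isomorphism, $c_p$ is a fixed nonzero rational multiple, independent of $p$ and $k$, of the primitive generator of $H^{2n-1}(\mathfrak{gl}_r,\mathbb Q)$.

In $H^*(G,\mathbb C)$ put
$$\mathbf c_p=\prod_\sigma\sigma^*c_p,\qquad\mathbf c_\infty=\prod_\sigma\sigma^*c_\infty,\qquad\mathbf b=\prod_\sigma\sigma^*(b_3\cdots b_{n-2}).$$
For $n=3$ we have $\mathbf b=1$.

**Lemma 1.** $\mathbf c_p=(R_p/R_\infty)\,\mathbf c_\infty$.

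*Proof.* The classes $\sigma^*c_p$ and $\sigma^*c_\infty$ are additive for block sums, so they are primitive in $H^{2n-1}(GL(R),\mathbb C)$. By the Milnor–Moore theorem, the space of primitive classes is dual to $K_{2n-1}(R)\otimes\mathbb C=K_{2n-1}(\mathcal O)\otimes\mathbb C$. The $d$ classes $\sigma^*c_\infty$ form a basis of it. The matrix expressing the $\sigma^*c_p$ in this basis has determinant $R_p/R_\infty$. Since the classes anticommute, the lemma follows. ∎

Call a linear form $\xi$ on $k^n$ *admissible* if it has coefficients in $\mathcal O_k$ and $\xi(e_1)$ is a unit. Such a form has no zero on the open unit polydisc $B_1$ about $e_1$. The formula
$$u_1(\xi_0,\dots,\xi_{n-1})=\mathrm d\log\xi_0\wedge\dots\wedge\mathrm d\log\xi_{n-1}$$
defines a cocycle with values in $\Omega^n(B_1)$. Indeed, its coboundary $\bigwedge_{i=1}^n\mathrm d\log(\xi_i/\xi_0)$ is an $n$-form pulled back from $\mathbb P^{n-1}$.

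Let $\Xi$ be the set of $d$-tuples $(\xi_\sigma)$ of admissible forms. Let $E\Xi$ be the contractible simplicial set of finite sequences in $\Xi$. The cup product of the $d$ copies of $u_1$ is a $G'$-equivariant $\Omega^{nd}$-valued cocycle on $E\Xi$. It defines
$$u\in H^{d(n-1)}(G',\Omega^{nd})=H^m(G',\mathcal F_0).$$

**Lemma 2.** *There is $\alpha\in\mathbb Q$, depending only on $n$, such that the image of $u$ in $H^m(G,\Omega)=H^m(G,k)$ is $\pm\alpha^d\mathbf c_p$.*

*Proof.* Let $K=1+qM_n(\mathcal O_k)$. By multiplicativity, it suffices to show that $u_1$ maps to $\alpha c_p$ in $H^{2n-1}(K,k)$.

Forms on $B_1$ can be integrated term by term over affine simplices with vertices in $Ke_1$. The series converge because the denominators divide factorials and $|q|<p^{-1/(p-1)}$. Stokes' formula holds, so integration together with the Alexander–Whitney map inverts the quasi-isomorphism $k\to\Omega(B_1)$ on group cochains. The image of $u_1$ is therefore represented by
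$$(g_0,\dots,g_{2n-1})\longmapsto\pm\int_{[g_{n-1}e_1,\dots,g_{2n-1}e_1]}u_1(g_0e_1^*,\dots,g_{n-1}e_1^*).$$

This cocycle is a convergent power series in the entries of the $g_i-1$. Its coefficients are rational and independent of $p$ and $k$. Differentiating at the identity gives a class in $H^{2n-1}(\mathfrak{gl}_n,\mathbb Q)$ depending only on $n$.

The cocycle vanishes on the subgroup fixing $e_1$ and $e_1^*$, so this class restricts to zero on $\mathfrak{gl}_{n-1}$. In degree $2n-1$, the kernel of that restriction is spanned by the primitive generator. Hence our cocycle has the same Lie algebra class as $\alpha c_p$, for some $\alpha$ as in the statement.

Differentiation identifies the direct limit of the analytic cohomology of open subgroups with Lie algebra cohomology [Ta]. So the two classes agree on an open subgroup of $K$. It has finite index, so they agree on $K$. ∎

It will follow in §7 that $\alpha\ne0$.

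## 4. The Eisenstein morphism

A *$j$-cochain* on a real vector space will mean an alternating function of affine simplices $x=(x_0,\dots,x_j)$. It is *supported in* a closed set if it vanishes on simplices missing that set. Let $\mathcal E(W)$ be the complex of $\mathbb Q$-valued cochains on $W_{\mathbb R}$ supported in $\{0\}$. Its cohomology is $H^*(W_{\mathbb R},W_{\mathbb R}\setminus0)$, which is spanned by the Thom class.

Let $\mathcal A(W)$ be the ring of analytic functions on $B_0\cap W_k$. Let $\mathcal P(W)$ be the complex of *periodic* $\mathcal A(W)$-valued cochains $f(x;z)$ on $W_{\mathbb R}$. Periodic means that $f(x+\lambda;z+\lambda)=f(x;z)$ for all $\lambda$ in some lattice $L=W\cap q\varpi^i\mathcal O^n$.

Let $\mathcal D(W)=\mathcal P(W)\otimes\bigwedge W_k^*$ be the total complex of periodic cochains with values in differential forms.

**Lemma 3.** *The inclusion $k\to\mathcal P(W)$ is a quasi-isomorphism, so $H^*(\mathcal D(W))=\bigwedge W_k^*$. The kernel $I_W$ of the restriction $\mathcal P(V)\to\mathcal P(W)$ is acyclic.*

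*Proof.* The $L$-periodic cochains compute $H^*(L,\mathcal A(W))$. Let $\partial_1,\partial_2,\dots$ be the derivatives along a basis of $L$, which is also a basis of $W_k$. Then $H^*(L,\mathcal A(W))$ is the Koszul cohomology of the operators
$$\exp(\partial_i)-1=\partial_i\cdot\sum_{j\ge0}\partial_i^j/(j+1)!\,.$$
For the Gauss norm of radius $r<1$ close to $1$, we have $\|\partial_i\|\le|q|/r<p^{-1/(p-1)}$. So the second factors are invertible. All these operators commute, so the Koszul complex is isomorphic to that of the $\partial_i$. This is the de Rham complex of an open polydisc, whose cohomology is $k$. Now pass to the limit over $L$. Filtering by form degree gives the assertion about $\mathcal D(W)$.

The restriction map is surjective. Indeed, lattices act freely on simplices, and analytic functions extend from $B_0\cap W_k$ to $B_0$. Hence $I_W$ is acyclic. ∎

Let $\mathcal S$ be the $\mathbb Q$-span of the characteristic functions of the sets $\lambda+q\varpi^i\mathcal O^n$, for $\lambda\in\Lambda$ and $i\in\mathbb Z$. Let $\mathcal S(W)$ be the space of their restrictions to $W$. Then $\mathcal S(0)=0$. We let $G$ act by
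$$(g\phi)(v)=\mathrm N(\det g)\,\phi(g^{-1}v),$$
so that the mean density $\mathrm{dens}(\phi)$ with respect to Lebesgue measure on $V_{\mathbb R}$ is invariant. We twist $\mathcal D(V)$ by the same character, so that $G$ acts trivially on its top cohomology $k\,\mathrm dz$. The spaces $\mathcal S(W)^*=\mathrm{Hom}(\mathcal S(W),k)$ form a diagram.

Define an equivariant chain map $\Theta:\mathcal S\otimes\mathcal E(V)\otimes\Omega\to\mathcal D(V)$ by
$$\Theta(\phi\otimes\tau\otimes\omega)(x;z)=\sum_{\lambda\in\Lambda}\phi(\lambda)\,\tau(x+\lambda)\,\omega(z+\lambda).\tag{2}$$
The sum is finite for each simplex $x$. *If $x\subset W_{\mathbb R}$, only the terms with $\lambda\in W$ contribute.*

For $W'\subset W$ put
$$A_{W',W}=I_W\otimes\big(\nu_{W'}\wedge\textstyle\bigwedge V_k^*\big)\subset\mathcal D(V).$$
This is a subcomplex, because on multiples of $\nu_{W'}$ the exterior derivative differentiates only along $W'$. It is acyclic by Lemma 3, on filtering by form degree. It grows when $W'$ grows or $W$ shrinks. The observation after (2) gives
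$$\phi|_W=0,\ \ \omega\in\mathcal F_{W'}\quad\Longrightarrow\quad\Theta(\phi\otimes\tau\otimes\omega)\in A_{W',W}.\tag{3}$$

Now let $\ell$ be a line meeting $\Lambda$, and let $\Omega_\ell$ be the de Rham complex of $B\cap\ell_k$. Define
$$\mathrm{res}:\mathcal F_\ell\to\nu_\ell\otimes\Omega_\ell,\qquad\nu_\ell\wedge\omega\mapsto\nu_\ell\otimes\omega|_\ell,$$
where $\nu_\ell$ has degree $d(n-1)$.

Let $A(\ell)\subset\mathcal D(\ell)$ consist of the cochains with values in top forms whose $0$-cochain component vanishes at $(x;z)=(0;0)$. It is acyclic by Lemma 3. Because $0\notin\Lambda$, formula (2) on $\ell$ induces
$$\Theta_\ell:\mathcal S(\ell)\otimes\mathcal E(\ell)\otimes\Omega_\ell/\Omega_\ell^d\longrightarrow\mathcal D(\ell)/A(\ell).$$
Project the target onto its top cohomology, and use $\mathcal E(\ell)\simeq\mathbb Q[-d]$. This gives a $P_\ell$-equivariant derived morphism
$$\varepsilon^\ell:\nu_\ell\otimes\Omega_\ell/\Omega^d_\ell\longrightarrow\mathcal S(\ell)^*[-d(n-1)].$$
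Here $P_\ell$ preserves the orientations of $\ell_{\mathbb R}$ and $(V/\ell)_{\mathbb R}$, since units of $R$ congruent to $1$ modulo $q$ have positive norm. Let $\mathbf e\in H^{d(n-1)}(P_\ell,\mathbb Q)$ be the Euler class of $(V/\ell)_{\mathbb R}$.

**Proposition 4.** *There is a derived morphism of diagrams $\varepsilon_W:\mathcal F_W/\mathcal F_0\to\mathcal S(W)^*$ with the following properties.*

*(a) The composite $k\to\Omega\to\mathcal F_V/\mathcal F_0\to\mathcal S^*$ sends $1$ to $\pm\mathrm{dens}$.*

*(b) For each line $\ell$ meeting $\Lambda$, we have $\varepsilon_\ell=\pm\,\mathbf e\cup(\varepsilon^\ell\circ\mathrm{res})$.*

*Proof.* Form the bar complexes
$$\widetilde{\mathcal F}_W=\bigoplus_{W_0\subsetneq\dots\subsetneq W_j\subset W}\mathcal F_{W_0}[j],\qquad\mathcal T=\bigoplus_{W_0\subsetneq\dots\subsetneq W_j\subset V}\big(\mathcal D(V)/A_{W_0,W_j}\big)[j].$$
Their differentials include the alternating sum of the maps that omit one $W_i$. The augmentation $\widetilde{\mathcal F}_W\to\mathcal F_W$ is a quasi-isomorphism, since the indexing poset has a largest element. For the same reason, and because each $A_{W_0,W_j}$ is acyclic, $\mathcal T\simeq\mathcal D(V)$.

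Projection onto top cohomology is a derived morphism $\mathcal T\to k[-nd]$. It yields a derived morphism $\mathrm{Hom}(\mathcal E(V),\mathcal T)\to k$.

By (3), applying $\Theta$ summand by summand gives chain maps
$$\widetilde{\mathcal F}_W\longrightarrow\mathrm{Hom}\big(\mathcal S(W),\mathrm{Hom}(\mathcal E(V),\mathcal T)\big).$$
They are equivariant and natural in $W$. They kill $\widetilde{\mathcal F}_0$ because $\mathcal S(0)=0$. This defines $\varepsilon$.

(a) A derived morphism between modules in degree zero is determined by its effect on $H^0$. Let $\tau$ be a Thom cocycle and let $\phi$ have period lattice $L$. Then $\Theta(\phi\otimes\tau\otimes1)$ is a cocycle on $V_{\mathbb R}/L$ with integral $\sum_{V/L}\phi$. Its class in $H^{nd}(L,k)=\bigwedge^{nd}V_k^*$ is therefore $\pm\mathrm{dens}(\phi)\,\mathrm dz$.

It remains to compare this identification with the one in Lemma 3. A linear form $\xi$, viewed in $H^1(L,k)$, is cohomologous in $C^*(L,\Omega(B_0))$ to $\pm\mathrm d\xi$: take the coboundary of the function $\xi$. Taking cup products proves (a).

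(b) The pairing on $\widetilde{\mathcal F}_\ell$ lands in the subcomplex
$$\mathcal T_\ell=\bigoplus\big(\nu_\ell\wedge\mathcal D(V)/A_{W_0,W_j}\big)[j],$$
where the sum is over chains in $\{0,\ell\}$. Restricting $x$ and $z$ to $\ell$, and augmenting, gives a quasi-isomorphism $\mathcal T_\ell\to\nu_\ell\otimes\mathcal D(\ell)/A(\ell)$. Both this map and the inclusion $\mathcal T_\ell\subset\mathcal T$ preserve the generator $\mathrm dz$ of top cohomology.

By the observation after (2), restriction sends $\Theta(\phi\otimes\tau\otimes\nu_\ell\wedge\omega)$ to
$$\nu_\ell\otimes\Theta_\ell(\phi|_\ell\otimes\tau|_\ell\otimes\omega|_\ell).$$
Finally, the restriction $\mathcal E(V)\to\mathcal E(\ell)$ represents $\pm\mathbf e\in\mathrm{Ext}_{P_\ell}^{d(n-1)}(\mathbb Q,\mathbb Q)$. This is because the Thom class of a bundle restricts, on a subbundle, to the Thom class of the subbundle times the Euler class of the quotient. ∎

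## 5. Lines and partial zeta values

Let $\ell$ be a line meeting $\Lambda$. Multiplying by a power of $\varpi$, we find $v\in\ell\cap\Lambda_0$. Identify $\ell$ with $F$ by $t\mapsto tv$. Put $\mathrm dt=\bigwedge_\sigma\mathrm dt_\sigma$, and normalize $\nu_\ell$ by $\nu_\ell\wedge\mathrm dt=\mathrm dz$.

The image $E$ of $\Gamma_\ell$ in $\mathcal O^\times$ has finite index, is torsion-free, and consists of units of norm $1$. Its action on $\mathbb R_{>0}^d/\mathbb R_{>0}$ through absolute values defines a fundamental class $[E]\in H_{d-1}(E,\mathbb Z)$.

For $s\in\mathbb Z_p\setminus\{1\}$, define $E$-invariant forms on $B\cap\ell_k=\{|t_\sigma-1|<1\}$ by
$$\omega_s=\mathrm N(t)^{-s}\mathrm dt,\qquad\eta_s=\frac{\iota\,\omega_s}{d(1-s)},$$
where $\iota$ is contraction with the Euler vector field. Then $\mathrm d\eta_s=\omega_s$. For an $E$-invariant $\phi\in\mathcal S(\ell)$, put
$$\mathfrak z(\phi,s)=\varepsilon^\ell(\nu_\ell\otimes\eta_s)(\phi)\in H^{d-1}(E,k).$$
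Let $\zeta(\phi,s)$ be the complex partial zeta function $\sum_{t\in F^\times/E}\phi(t)|\mathrm Nt|^{-s}$.

**Proposition 5.** *The function $s\mapsto\langle\mathfrak z(\phi,s),[E]\rangle$ is continuous on $\mathbb Z_p\setminus\{1\}$. For odd $j>0$, its value at $-j$ is $\pm2^{-d}\zeta(\phi,-j)$, with a sign independent of $j$ and $\phi$.*

*Proof.* The inverses and de Rham homotopies used in Lemma 3 are continuous operators. So the construction of $\varepsilon^\ell$ also works with $\mathcal A(\ell)$ replaced by the continuous maps $\mathbb Z_p\to\mathcal A(\ell)$, compatibly with evaluation at each $s$. Applying it to the continuous family $\iota\,\omega_s$ proves continuity.

Lemma 3 also holds for polynomials in place of analytic functions. For $s=-j$ we may therefore compute with polynomial forms over $\mathbb C$. We make three reductions.

1. Passing to a subgroup of finite index multiplies both sides by the index. So we may assume that $E$ is totally positive.
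2. By equivariance under the scalar $\varpi$, replacing $\phi$ by $\phi-\mathrm N(\varpi)\phi(\cdot/\varpi)$ multiplies both sides by $1-\mathrm N(\varpi)^{1+j}\neq0$. So we may assume that $\phi$ has mean zero.
3. Choose $\delta>0$ with $|\mathrm Nt|>\delta$ on the support of $\phi$. We may replace $\mathcal E(\ell)$ by the complex of cochains supported in a compact subset of $\{|\mathrm Nt|\le\delta\}$. This set is $E$-stable and star-shaped, so the cohomology is unchanged. It misses the support of $\phi$, so $\Theta_\ell(\phi\otimes-)$ is still defined.

Next we regularize sums, as in [CN]. Call a smooth function $f$ on $\mathbb R^d$ a *symbol* if, for some $C$ and all $i$, its derivatives of order $i$ are $O(|t|^{C-i})$ at infinity. On an $E$-stable lattice containing its support, $\phi$ is a linear combination of nontrivial characters $\chi$. Choose $\lambda_0$ with $\chi(\lambda_0)\ne1$, put $\nabla f=f(\cdot+\lambda_0)-f$, and define
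$${\sum}^*\chi f=(\chi(\lambda_0)^{-1}-1)^{-i}\sum\chi\,\nabla^if\qquad(i\gg0).$$
Summation by parts shows that this is independent of the choices and is the ordinary sum when $C<-d$. It is compatible with translations and with $E$, and it is holomorphic in holomorphic families of symbols.

Differential forms give cochains by integration. Using $\sum^*$ in (2), we thus extend $\Theta_\ell(\phi\otimes-)$ to an $E$-equivariant chain map on
$$(\text{forms with symbol coefficients})\otimes(\text{polynomial forms}),$$
with values in $\mathcal D(\ell)$.

Let $\beta'$ be a cycle of total degree zero in $C_*\big(E,\Omega_c^\bullet(\mathbb R^d_{>0}/\mathbb R_{>0})\big)$ representing the constant function $1$ on the quotient torus. Its degree-zero component $\beta_0'$ satisfies $\sum_{\epsilon\in E}\epsilon\beta_0'=1$. By Poincaré duality, its class is $\pm[E]$ times the generator of $H_c^{d-1}$. Pull $\beta'$ back along $t\mapsto(|t_\sigma|)$, and put
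$$\beta=\mathrm{sgn}(\mathrm Nt)\,\rho(|\mathrm Nt|)\,\beta',$$
where $\rho$ is smooth, vanishes near $0$, and equals $1$ on $[\delta,\infty)$.

The chain $\beta$ has symbol coefficients. Its total differential $\mathrm d\beta$ has compact support in $\{|\mathrm Nt|\le\delta\}$. Each of the $2^d$ orthants makes the same contribution to the class of $\mathrm d\beta$, because $\mathrm{sgn}(\mathrm Nt)$ corrects the orientation. So $\mathrm d\beta$ represents $\pm2^d[E]$ times the Thom class.

It follows that $\pm2^d\langle\mathfrak z(\phi,-j),[E]\rangle\,\mathrm dt$ is the image in top cohomology of $\Theta_\ell(\phi\otimes\mathrm d\beta\otimes\eta_{-j})$. This cycle is homologous to $-\Theta_\ell(\phi\otimes\beta\otimes\omega_{-j})$. Modulo $A(\ell)$, the latter is
$$-{\sum_t}^*\phi(t)\beta_0(t)\,\mathrm N(t)^j\,\mathrm dt .$$
Since $j$ is odd, this sum is the value at $s=-j$ of the entire function $\sum^*\phi\,\rho\,\beta_0'\,|\mathrm Nt|^{-s}$. For $\mathrm{Re}\,s>1$ that function equals $\zeta(\phi,s)$. ∎

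Let $\phi_0$ be the characteristic function of $\Lambda_0$. Put
$$Z_v(s)=\pm2^d\langle\mathfrak z(\phi_0|_\ell,s),[E]\rangle,$$
with the sign chosen so that $Z_v(-j)=\zeta(\phi_0|_\ell,-j)$ for odd $j>0$.

## 6. The Borel–Serre boundary

Let $X=X_n^d$ and $D=\dim X$. We recall the following from [BS1]. The bordification $\overline X$ is a contractible manifold with corners on which $PGL_n(F)$ acts smoothly, and $\Gamma\backslash\overline X$ is compact. The boundary $Y$ is the union of closed faces $Y_W$, for $0\ne W\ne V$. An intersection of faces is nonempty exactly when the subspaces form a flag, and it is then contractible.

We use smooth singular chains, and put $C_*(Y)=\sum_WC_*(Y_W)$. For a simplex $\Delta$ in a face, let $W(\Delta)$ be the smallest $W$ with $\Delta\subset Y_W$. If $\Delta'$ is a face of $\Delta$, then $W(\Delta')\subset W(\Delta)$. So a diagram $M$ defines a cochain complex
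$$C^*(Y;M)=\prod_\Delta M_{W(\Delta)}.$$
We write $H_G^*(Y;M)$ for its $G$-hypercohomology. Derived morphisms of diagrams act on these groups. For constant $M$ they are the usual equivariant cohomology groups.

**Lemma 6.** *The image of $u$ in $H^m_{G'}(Y;\mathcal F)$ is zero.*

*Proof.* Call $W$ *far* if, for some $\sigma$, an admissible form vanishes on $W_\sigma=W\otimes_{F,\sigma}k$. Subspaces of far subspaces are far. Let $Y'$ be the union of the faces $Y_W$ with $W$ far.

If $W\ne V$ is not far, then $B/W$ is a polydisc of positive dimension centred at $0$. The scalar $a$ multiplies its monomial top forms by $(1+q)^{-i}$ with $i\ge1$. Since $|(1+q)^i-1|\ge|q|/i$, the operator $a-1$ is bijective on top forms. So it is a quasi-isomorphism of $\mathcal F_W$. As $a$ is central and acts trivially on $Y$, we get
$$H^*_{G'}(Y;\mathcal F)\cong H^*_{G'}(Y';\mathcal F).$$

We show that $u$ already vanishes in $H^m_{G'}(Y';\mathcal F_0)$. For far $W$, let $E_W\subset E\Xi$ consist of the sequences for which there is a $\sigma$ such that all their $\sigma$-components vanish on $W_\sigma$. This is a nonempty union of full simplicial sets with a common vertex, so it is contractible. It shrinks as $W$ grows. The cocycle $u$ vanishes on it, because $n$ linear forms vanishing on $W_\sigma\neq0$ are dependent.

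To a simplex $\Delta$ of $Y'$ assign $E_W$, where $W$ is the largest far subspace with $\Delta\subset Y_W$. This is an equivariant acyclic carrier. Tensor $C_*(Y')$ with a free resolution of $\mathbb Z$ over $G'$. The acyclic carrier theorem gives an equivariant augmentation-preserving chain map from this complex to $C_*(E\Xi)$, carried by the $E_W$. It pulls $u$ back to zero. ∎

Write $\mathcal S^*_\bullet$ for the diagram $W\mapsto\mathrm{Hom}(\mathcal S(W),\mathbb C)$.

**Lemma 7.** *(a) $H_{G^1}^{D-1}(Y;\mathbb C)=0$.*

*(b) Restriction to the faces attached to lines is injective:*
$$H_G^{D-1}(Y;\mathcal S^*_\bullet)\hookrightarrow\prod_{\ell\bmod G}H^{D-1}(P_\ell,\mathcal S(\ell)^*).$$

*Proof.* Consider a flag of nonzero proper subspaces whose largest member $W$ has dimension $r$. Let $P\subset G$ be its stabilizer and $P^1=P\cap G^1$. We claim that
$$H_j(P^1,\mathbb Q)=0\quad\text{for }j>D-dr(n-r),\tag{4}$$
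$$H_j(P,\mathcal S(W))=0\quad\text{for }j>D-d(r-1)(n-r).\tag{5}$$

Let $U\subset P^1$ be the abelian subgroup acting trivially on $W$ and on $V/W$. Then $U\otimes\mathbb Q=\mathfrak u:=\mathrm{Hom}_F(V/W,W)$.

Suppose the flag has $i$ members, and its graded pieces have dimensions $n_0,\dots,n_i$. The group $P^1/U$ is an iterated extension of three groups: a unipotent group, a subgroup of $(R^\times)^i$, and a $\{\varpi\}$-arithmetic subgroup of $\prod SL_{n_h}$. We bound their rational homological dimensions.

- The first is bounded by the dimension over $\mathbb Q$ of the corresponding unipotent algebraic group.
- The second is at most $id$, since $R^\times$ has rank $d$.
- By [BS2, §6], the virtual cohomological dimension of an $S$-arithmetic subgroup of a semisimple group is the dimension of the symmetric space, minus the $F$-rank, plus the local ranks at the finite places in $S$. With exactly one prime inverted these ranks cancel, leaving $d\sum\dim X_{n_h}$.

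By the Langlands decomposition of $X$, the three bounds add up to $D-\dim_{\mathbb Q}\mathfrak u$. Hence
$$\mathrm{hd}_{\mathbb Q}(P^1/U)\le D-dr(n-r).\tag{6}$$

Choose a decomposition $R^n=(W\cap R^n)\oplus M$. The element $\varpi^{n-r}\oplus\varpi^{-r}$ is central in $P^1/U$. It has no eigenvalue $1$ on $H_b(U,\mathbb Q)=\bigwedge^b\mathfrak u$ for $b>0$, as one sees by taking norms to $\mathbb Q$. Central elements act trivially on homology, so only the row $b=0$ of the Hochschild–Serre spectral sequence is nonzero. Now (6) gives (4).

For (5), note that $U$ acts trivially on $\mathcal S(W)$. For the scalar $\varpi\in G$, the operator $\varpi-1$ is injective on $\mathcal S(W)$. Indeed, a nonempty set of nonzero vectors in a lattice cannot be stable under division by $\varpi$. Therefore
$$H_b(U\times\varpi^{\mathbb Z},\mathcal S(W))=\textstyle\bigwedge^b\mathfrak u\otimes\mathcal S(W)_\varpi .$$
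The group $P/(U\times\varpi^{\mathbb Z})$ contains $P^1/U$ with finite index, so it also satisfies the bound (6). Its central element $1\oplus\varpi$ acts by $\mathrm N(\varpi)^{n-r}$ on $\mathcal S(W)$ and by $\varpi^{-1}$ on $\mathfrak u$. Taking norms shows that the eigenvalue $1$ can occur only for $b=d(n-r)$. This proves (5).

Now filter $C^*(Y;-)$ by $r=\dim W(\Delta)$. The graded piece at $W$ is dual to
$$C_*(Y_W)\Big/\sum_{W'\subsetneq W}C_*(Y_W\cap Y_{W'}),$$
tensored with $\mathcal S(W)$ in case (b). Its Mayer–Vietoris resolution has one term for each flag with largest member $W$. A flag with $i$ members is placed in degree $i-1\le r-1$.

In case (a), by (4), all contributions lie in degrees at most $D-dr+r-1<D-1$.

In case (b), the kernel of restriction on cochains consists of the pieces with $r\ge2$. By (5), they contribute only in degrees at most $D-(d-1)(r-1)$. This is at most $D-2$, because $d\ge3$. ∎

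Finally, the invariant volume form of $X$ extends smoothly to $\overline X$. In the coordinates $t_h\ge0$ of a corner, it is $\prod t_h^{m_h-1}\mathrm dt_h$ times a smooth form on the stratum. Here the $m_h$ are the positive integer coefficients of the sum of the roots in the unipotent radical [Bo2, §4].

Integration over simplices thus defines an equivariant relative class
$$\mathrm{vol}^{\rm rel}\in H_G^D(\overline X,Y;\mathbb C).$$
It lifts the volume class, and its integral over $\Gamma\backslash\overline X$ is $\mathrm{vol}(\Gamma\backslash X)$. The same construction applies to $X'=X_{n-1}^d$.

## 7. The p-adic Siegel formula and Theorem A

Fix Haar measures on $SL_n(\mathbb R)$ and on the stabilizer of $e_1$ whose quotient is Lebesgue measure. By products and conjugation, they determine a measure on the stabilizer $H_v\subset SL_n(\mathbb R)^d$ of each nonzero $v\in V$. Put
$$\mu(v)=\mathrm{vol}\big((\Gamma\cap H_v)\backslash H_v\big).$$
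There are finitely many $\Gamma$-orbits of lines meeting $\Lambda_0$. Choose representatives $\ell$, and vectors $v_\ell\in\ell\cap\Lambda_0$.

**Theorem 8.** *We have*
$$\alpha^d\,\frac{R_p}{R_\infty}\,\mathrm{dens}(\phi_0)\,\mathrm{vol}(\Gamma\backslash X)\ \doteq\ \sum_\ell\mu(v_\ell)\,Z_{v_\ell}(n).$$

*Proof.* **Step 1: passage to the boundary.** Represent $u$ by a $G'$-equivariant hypercocycle on $\overline X$ with values in $\mathcal F_0$. By Lemma 6, its restriction to $Y$ is the coboundary of a cochain $f$ with values in the diagram $\mathcal F$.

The pair $(u,f)$ defines a relative class
$$u^{\rm rel}\in H_G^m(\overline X,Y;\Omega)=H_G^m(\overline X,Y;k).$$
Modulo $\mathcal F_0$, the cochain $f$ is a cocycle. It defines $\bar f\in H_{G'}^{m-1}(Y;\mathcal F/\mathcal F_0)$, whose image under the connecting map is $u|_Y$. Put
$$\theta=\varepsilon(\bar f)\in H_G^{m-1}(Y;\mathcal S^*_\bullet).$$

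Modulo $\mathcal F_0$, the pair $(u,f)$ becomes $(0,\bar f)$. Apply $\varepsilon_V$ and Proposition 4(a). This shows that $\mathrm{dens}\cdot u^{\rm rel}$ is, up to sign, the coboundary of $\theta$ in $H_G^m(\overline X,Y;\mathcal S^*)$. Multiply by $\mathbf b$, restrict to $\Gamma$, evaluate at $\phi_0$ and integrate:
$$\mathrm{dens}(\phi_0)\int_{\Gamma\backslash\overline X}u^{\rm rel}\,\mathbf b=\pm\int_{\Gamma\backslash Y}\theta(\phi_0)\,\mathbf b.\tag{7}$$

**Step 2: the interior integral.** By Lemmas 1 and 2 and (V1), the classes $u^{\rm rel}\mathbf b$ and $\alpha^d(R_p/R_\infty)\mathrm{vol}^{\rm rel}$ have images in $H^D(G^1,\mathbb C)$ that agree up to $\doteq$. By Lemma 7(a), the map $H^D_{G^1}(\overline X,Y;\mathbb C)\to H^D(G^1,\mathbb C)$ is injective. So, up to $\doteq$, the left side of (7) is the left side of the theorem.

**Step 3: the class $\theta$ on the face of a line.** Let $\theta_\ell$ be the restriction of $\theta$ to $Y_\ell$. It is zero if $\ell$ misses $\Lambda$, since then $\mathcal S(\ell)=0$.

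Otherwise use the notation of §5, and extend $v$ to a basis of $V$ of determinant $1$. At the point $tv$ we have
$$u_1(\xi_0,\dots,\xi_{n-1})=\frac{\det(\xi_0,\dots,\xi_{n-1})}{\prod_i\xi_i(v)}\;t^{-n}\,\mathrm dz_1\wedge\dots\wedge\mathrm dz_n .$$
So the cocycle $\mathrm{res}(u)$ takes values in the stable line spanned by $\nu_\ell\otimes\omega_n$. Write
$$\mathrm{res}(u)=\gamma\cdot\nu_\ell\otimes\omega_n .$$

The scalar $a$ acts nontrivially on $H^*(\nu_\ell\otimes\Omega_\ell)=k\nu_\ell$. Hence $\nu_\ell\otimes\Omega_\ell$ has no $(P_\ell\times\langle a\rangle)$-cohomology. It follows that $\mathrm{res}(u)$ has a unique preimage under the connecting map from $\nu_\ell\otimes\Omega_\ell/\Omega_\ell^d$.

One preimage is $\mathrm{res}(\bar f)$. Another is $\pm\gamma\cdot\nu_\ell\otimes\eta_n$, because contraction with the Euler field is equivariant. The two are therefore equal. Put $\vartheta_\ell=\varepsilon^\ell(\mathrm{res}\,\bar f)$. With Proposition 4(b) we obtain
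$$\theta_\ell=\pm\,\mathbf e\,\vartheta_\ell,\qquad\vartheta_\ell(\phi_0)|_{\Gamma_\ell}=\pm\,\gamma\cup\mathfrak z(\phi_0|_\ell,n).\tag{8}$$

Let $U_\ell$ be the intersection of $\Gamma$ with the unipotent radical of the stabilizer of $\ell$. Its elements are maps $x\mapsto x+w(x)v$ with $w\in(V/\ell)^*$. Such an element sends $\xi$ to $\xi-\xi(v)w$. On $U_\ell$, the $\sigma$-factor of $\gamma$ is therefore
$$\sigma\det(w_1-w_0,\dots,w_{n-1}-w_0),$$
which is $(n-1)!$ times the oriented volume of a simplex. Thus
$$\langle\gamma,[U_\ell]\rangle=\pm(n-1)!^d\,\mathrm{covol}(U_\ell).\tag{9}$$

**Step 4: the boundary integral.** The face of $\ell$ is
$$Y_\ell=(U_\ell\otimes\mathbb R)\times(\mathbb R^d_{>0}/\mathbb R_{>0})\times\overline{X'},$$
and its projection to $\overline{X'}$ is $P_\ell$-equivariant. The preimage of $\partial\overline{X'}$ is $\partial Y_\ell$, the intersection of $Y_\ell$ with the other faces. Let $\mathrm{vol}^{\rm rel}_\ell\in H^*_{P_\ell}(Y_\ell,\partial Y_\ell)$ be the pullback of the relative volume class of $X'$. By (V2) and (V3), its image in $H^*(P_\ell)$ is $\doteq\mathbf e\,\mathbf b$.

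The relative classes $\mathrm{vol}_\ell^{\rm rel}\,\vartheta_\ell$ form a $G$-equivariant family. They extend by zero to a class in $H_G^{D-1}(Y;\mathcal S^*_\bullet)$. By (8), this class and $\theta\,\mathbf b$ have the same restriction to every $Y_\ell$, up to one factor $\pm\kappa^d$. By Lemma 7(b), they are equal up to that factor. Hence
$$\int_{\Gamma\backslash Y}\theta(\phi_0)\,\mathbf b\ \doteq\ \sum_\ell\int_{\Gamma_\ell\backslash Y_\ell}\gamma\cup\mathrm{vol}_\ell^{\rm rel}\cup\mathfrak z(\phi_0|_\ell,n).$$

Let $\Gamma''$ be the image of $\Gamma\cap H_v$ in $SL(V/\ell)$. The manifold $\Gamma_\ell\backslash Y_\ell$ is an iterated bundle. Its first fibre is the torus of $U_\ell$, its second fibre is $\Gamma''\backslash\overline{X'}$, and its base is the torus of $E$. Integrating successively and using (9), the term for $\ell$ is
$$\doteq\ \mathrm{covol}(U_\ell)\,\mathrm{vol}(\Gamma''\backslash X')\,Z_v(n)\ \doteq\ \mu(v)\,Z_v(n).\qquad∎$$

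Let $\mathfrak c(v)$ be the ideal generated by the coordinates of $v$. The classical counterpart of Theorem 8 is the following.

**Lemma 9.** *The map $v\mapsto\mathfrak c(v)$ is a bijection from $\Gamma\backslash\Lambda_0$ to the set of nonzero ideals of $\mathcal O$ prime to $p$. We have $\mu(v)=\mu(e_1)\,\mathrm N\mathfrak c(v)^{-n}$, and*
$$\mathrm{dens}(\phi_0)\,\mathrm{vol}(\Gamma\backslash X)\doteq\mu(e_1)\,\zeta_F^{(p)}(n).$$

*Proof.* Let $\widehat\Gamma$ be the closure of $\Gamma$ in the finite adelic points of $SL_n$. At $p$ it acts transitively on $e_1+q(\mathcal O\otimes\mathbb Z_p)^n$. At the other primes its orbits are classified by the content ideal. Every ideal prime to $p$ occurs as a content, by the Chinese remainder theorem.

The stabilizer $SL_{n-1}\ltimes\mathbb G_a^{n-1}$ has strong approximation. So vectors of $\Lambda_0$ in one $\widehat\Gamma$-orbit lie in one $\Gamma$-orbit. For the same reason, $\mu(v)$ is inversely proportional to the volume of the stabilizer of $v$ in $\widehat\Gamma$. It is therefore proportional to the volume of the orbit $\widehat\Gamma v$, and so to $\mathrm N\mathfrak c(v)^{-n}$.

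Siegel's mean value theorem [Si; We, Ch. III] says that the average of $\sum_{v\in\Lambda_0}h(g^{-1}v)$ over $\Gamma\backslash SL_n(\mathbb R)^d$ is $\mathrm{dens}(\phi_0)\int h$, for $h\in C_c(V_{\mathbb R})$. Unfolding the sum gives
$$\mathrm{dens}(\phi_0)\,\mathrm{vol}\big(\Gamma\backslash SL_n(\mathbb R)^d\big)=\sum_{v\in\Gamma\backslash\Lambda_0}\mu(v).\qquad∎$$

**Proof of Theorem A.** By Proposition 5 and Lemma 9, for odd $j>0$,
$$\sum_\ell\mathrm N\mathfrak c(v_\ell)^{j}\,Z_{v_\ell}(-j)=\zeta_F^{(p)}(-j).$$
Let $-j$ tend to $n$ as in (1). By continuity,
$$\sum_\ell\mu(v_\ell)Z_{v_\ell}(n)=\mu(e_1)\,\zeta_{F,p}(n).$$
Theorem 8 and Lemma 9 now give
$$\zeta_{F,p}(n)=\epsilon(d)\,\kappa^d\,\frac{R_p}{R_\infty}\,\zeta_F^{(p)}(n).\tag{10}$$
Here $\kappa\in\mathbb R$ depends only on $n$, and $\epsilon(d)=\pm1$ depends only on $n$ and $d\bmod4$. Neither depends otherwise on $F$, or on $p$.

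To determine the constant, take $p=3$. Let $\mathbb B_i$ be the layer of degree $3^i$ in the cyclotomic $\mathbb Z_3$-extension of $\mathbb Q$. Consider the real abelian fields
$$\mathbb B_1,\qquad\mathbb B_1(\sqrt5),\qquad\mathbb B_2,\qquad\mathbb B_1(\sqrt2,\sqrt5),$$
of degrees $3,6,9,12$.

For each of them, $\zeta_{F,3}(n)$ is a product of values $L_3(n,\chi\psi)$. Here $\psi$ has $3$-power order and conductor, and $\chi$ is trivial or quadratic of conductor $5$, $8$ or $40$. These values are specializations of the Iwasawa series of $\chi$ [Wa, Thm. 7.10].

For trivial $\chi$, the numerator of that series is a unit [Wa, Lemma 7.12]. For the other three characters, $L(-1,\chi)$ equals $-\tfrac25$, $-1$ and $-14$ respectively. So $L_3(-1,\chi)=(1-3\chi(3))L(-1,\chi)$ is a $3$-adic unit, and the series is a unit. Thus $\zeta_{F,3}(n)\ne0$ for all four fields.

Theorem A holds for abelian fields [BBJR, §§2, 4]. So (10) gives $\epsilon(d)\kappa^d=1$ for $d=3,6,9,12$. In particular $\kappa=\pm1$, and then $\epsilon(d)\kappa^d$ depends only on $d\bmod4$. The four degrees cover all residues modulo $4$. Hence $\epsilon(d)\kappa^d=1$ for every $d$. ∎

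## 8. Proof of Theorem B

Each of the finitely many functions $L_p(s,\omega^{2i},F)$ is a quotient of nonzero Iwasawa power series, so it has finitely many zeros. This proves the last assertion.

Now assume $\zeta_{F,p}(n)\neq0$. Write $\sim$ for equality up to a $p$-adic unit. Put
$$H^i=H^i(\mathcal O[1/p],\mathbb Z_p(n)),\qquad H^i_{\rm loc}=\bigoplus_{\mathfrak p\mid p}H^i(F_{\mathfrak p},\mathbb Z_p(n)),\qquad J^i=H^i(\mathcal O[1/p],\mathbb Q_p/\mathbb Z_p(1-n)).$$
We use three known results.

1. The Rost–Voevodsky theorem gives $K_{2n-i}(\mathcal O)\otimes\mathbb Z_p\cong H^i$ for $i=1,2$ [Wb, Ch. VI]. For $i=1$ this map is rationally the Chern character. Its composite with the Bloch–Kato logarithm is $\mathrm{reg}_p$, up to sign [HK2].

2. Since $1-n$ is even and $\zeta_{F,p}(n)\neq0$, Wiles's main conjecture [Wi] and the standard descent (see [BN, KN]) give $J^2=0$ and $\zeta_{F,p}(n)\sim\#J^1/\#J^0$.

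3. Give $\mathcal O\otimes\mathbb Z_p$ volume $1$. Measure a subgroup of finite index in $H^1_{\rm loc}$ by the order of its torsion times the volume of its image under the Bloch–Kato logarithm. Since $p$ is unramified, [BK, Thm. 4.2] and local duality give
$$\mathrm{vol}(H^1_{\rm loc})\sim(n-1)!^{-d}\,\#H^2_{\rm loc}\prod_{\mathfrak p\mid p}(1-\mathrm N\mathfrak p^{-n}).$$

As $J^2=0$, the Poitou–Tate sequence is
$$0\to H^1\to H^1_{\rm loc}\to(J^1)^\vee\to H^2\to H^2_{\rm loc}\to(J^0)^\vee\to0 .$$
By the first result, $\mathrm{vol}(H^1)\sim\#H^1_{\rm tors}/R_p$. Hence
$$\zeta_{F,p}(n)\sim\frac{\mathrm{vol}(H^1_{\rm loc})}{\mathrm{vol}(H^1)}\cdot\frac{\#H^2}{\#H^2_{\rm loc}}\sim\frac{\#H^2}{(n-1)!^d\,\#H^1_{\rm tors}}\;R_p\prod_{\mathfrak p\mid p}(1-\mathrm N\mathfrak p^{-n}).$$
Comparing with Theorem A, we find
$$(n-1)!^d\,Q\sim\#H^2/\#H^1_{\rm tors}.$$
The functional equation gives, up to sign,
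$$\zeta_F^*(1-n)=\Big(\frac{(n-1)!}{2}\Big)^d\,d_F^{\,n-1}\,Q\,(2\pi)^{d(1-n)}R_\infty .$$
Since $p\nmid2d_F$, Theorem B follows. ∎
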